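\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{Cr}[Th]{Corollary}
\newenvironment{enuma}{\begin{enumerate}[\rm(a)]}{\end{enumerate}}

\newcommand{\calf}{\mathcal{F}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Aone}{\mathbb{A}^1}
\newcommand{\Pone}{\mathbb{P}^1}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\sylp}[1]{\textup{Syl}_p(#1)}
\newcommand{\Aut}{\textup{Aut}}
\newcommand{\Kum}{\textup{Kum}}
\newcommand{\KG}{\textup{KG}}
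\newcommand{\ord}{\textup{ord}}
\newcommand{\genus}{\textup{gen}}
\newcommand{\nsg}{\trianglelefteq}
\newcommand{\sminus}{\smallsetminus}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}\ }

\begin{document}

\title[Realizability of fusion systems by simple groups]
{Realizability of fusion systems by simple groups: direct factors and reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two theorems that produce normal subgroups of a finite group from its $p$-local structure. They hold at every prime, and their proofs do not use the classification of finite simple groups. The first says that if a Sylow $p$-subgroup is the direct product of two strongly closed subgroups, then each factor is a Sylow subgroup of its normal closure. Thus the fusion system of a simple group is indecomposable. The second compares the largest $p'$-quotient of a group with abelian Sylow $p$-subgroups to those of its $p$-local subgroups. Together they show that an abelian Sylow subgroup of a simple group is homocyclic, and that its automizer is irreducible and generated by reflections over finite fields, of large order. The proofs work by deforming and degenerating Galois covers of the affine line in characteristic $p$.
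\end{abstract}

\maketitle

\section*{Introduction}

A finite group $G$ with Sylow $p$-subgroup $S$ \emph{realizes} the fusion system $\calf_S(G)$, which records the conjugation maps in $G$ between subgroups of $S$. Broto, M\o ller, Oliver, and Ruiz \cite{BMOR} reduce questions about realizability and tameness to the components of a fusion system. To compare these with the components of a group, they need to know the shape of the fusion systems of simple groups. That information comes from the classification of finite simple groups (see \cite[Theorem 4.5]{BMOR}, which rests on \cite{OR,FF}). A similar comparison is needed in Aschbacher's program for reproving parts of the classification through fusion systems \cite{AO}, where it cannot be read off from the final list. This leads to the question of what can be proved directly about the fusion system of an unknown simple group.

A subgroup $T\le S$ is \emph{strongly closed} if it contains every element of $S$ that is $G$-conjugate to an element of $T$. Our first theorem is the following.

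\begin{Th}\label{ThA}
Let $G$ be a finite group, and assume that $S\in\sylp G$ is the direct product of strongly closed subgroups $T$ and $U$. Then $T$ and $U$ are Sylow $p$-subgroups of their normal closures $\gen{T^G}$ and $\gen{U^G}$. In particular, $[\gen{T^G},\gen{U^G}]\le O_{p'}(G)$.
\end{Th}

\begin{Cr}\label{CrB}
If $O_{p'}(G)=1$ and $O^{p'}(G)=G$, then every direct factorization of $\calf_S(G)$ is induced by a direct factorization of $G$. In particular, the fusion system of a finite simple group is indecomposable.
\end{Cr}

For $p=2$, Theorem \ref{ThA} is a case of Goldschmidt's product fusion theorem \cite{Gs}. For odd $p$, it can be deduced from the classification through the work of Flores and Foote \cite{FF}. What is new is a proof independent of the classification. I know of no earlier such proof for odd $p$, even when $S$ is abelian.

The second theorem concerns normal subgroups of index prime to $p$. Let $w$ be an automorphism, of order prime to $p$, of an abelian $p$-group $S\ne1$, and set $q=|\Omega_1(S)|$. We say that $w$ is of \emph{Singer type} if it acts irreducibly on $\Omega_1(S)$ and has order at least $(q-1)/(p-1)$. We call $w\neq1$ a \emph{generalized reflection} if its restriction to $[S,w]$ is of Singer type. When $[S,w]$ is cyclic the conditions are automatic, and we recover the usual pseudoreflections.

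\begin{Th}\label{ThC}
Let $G$ be a finite group with an abelian Sylow $p$-subgroup $S\ne1$. Then $N_G(S)\cap O^{p'}(G)$ is generated by the subgroups
\[ N_G(S)\cap O^{p'}(C_G(Q)) \qquad (1\ne Q\le S), \]
together with those of its $p'$-elements that induce automorphisms of Singer type on $S$.
\end{Th}

To my knowledge, Theorem \ref{ThC} is new even if the classification is assumed. The two theorems together explain why reflection groups appear in the local structure of simple groups.

\begin{Cr}\label{CrD}
Let $G$ be a finite group with an abelian Sylow $p$-subgroup $S\ne1$.
\begin{enuma}
\item If $O^{p'}(G)=G$, then $\Aut_G(S)$ is generated by generalized reflections.
\item If $G$ is simple, then in addition $S$ is homocyclic, and $\Aut_G(S)$ acts irreducibly on $\Omega_1(S)$.
\end{enuma}
\end{Cr}

For groups of Lie type in characteristic other than $p$, the occurrence of reflection groups as automizers is well known \cite{BMM}. Rouquier \cite{Ro} used the classification to obtain a version of this for other simple groups, with reflections over extension fields. Such fields cannot be avoided: for $G=\textit{PSL}_2(q)$ with $q$ a power of an odd prime $p$, the automizer is cyclic of order $(q-1)/2$. The closest results I know that avoid the classification are Walter's theorem \cite{Wa} for $p=2$, and the theorem of Smith and Tyrer \cite{ST}, which rules out an automizer of order $2$ when $G$ is simple and $S$ is noncyclic. Corollary \ref{CrD} shows that an abelian automizer in a simple group always has order at least $(q-1)/(p-1)$.

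Theorem \ref{ThC} also applies to torsion endotrivial modules, for which we refer to \cite{CT,Gr}. The $p$-nilpotent case of the next statement goes back to Navarro and Robinson \cite{NR}.

\begin{Cr}\label{CrE}
Assume that $1\ne S\in\sylp G$ is abelian, and that $\Aut_G(S)$ has no element of Singer type. Let $k$ be an algebraically closed field of characteristic $p$. Then every indecomposable $kG$-module whose restriction to $S$ is the sum of $k$ and a free module is one-dimensional.
\end{Cr}

The proofs are geometric. A \emph{tail} is a $G$-Galois cover of the projective line in characteristic $p$ that is branched only at infinity. From a counterexample to either theorem we obtain a tail whose ramification at infinity could not occur if the expected normal subgroup existed. We choose such a ``bad'' tail whose largest ramification break is minimal. The group theoretic hypotheses let us introduce new parameters into its local monodromy. When these parameters are made to degenerate, a bad tail must appear in the reduction, and we show that it has a smaller break.

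The geometric tools have a long history. Reduction of covers with wild branch cycles, and the study of their tails, are due to Raynaud \cite{R1,R2}. The gluing constructions are of the kind used by Harbater \cite{Ha}, and Pries \cite{Pr} used degeneration to lower conductors. The variation formulas in Section \ref{s:val} are versions of results in \cite{Lu,Rm,Ke,CTT,Te}. We prove them in the form needed here, in all characteristics and relative to a strongly closed subgroup.

Sections \ref{s:covers} and \ref{s:val} contain background on covers, first in characteristic $p$ and then over valued fields. Tails are constructed in Section \ref{s:constr}, and are related to normal subgroups in Section \ref{s:bal}. Theorem \ref{ThA} and Corollary \ref{CrB} are proved in Section \ref{s:prod}, and the remaining results in Section \ref{s:ab}.

\smallskip\noindent\textbf{Notation:}
The prime $p$ is fixed, and $k$ denotes an algebraically closed field of characteristic $p$, which we enlarge when convenient. We write $\Aut_G(S)=N_G(S)/C_G(S)$. When $T$ is strongly closed in $S\in\sylp G$, we let $\calt$ be the union of its $G$-conjugates. For each $p$-subgroup $P\le G$, the set $P\cap\calt$ is a normal subgroup of $N_G(P)$, as one sees by conjugating $P$ into $S$.

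\section{Covers of the projective line}\label{s:covers}

We begin by fixing terminology and recalling some facts about ramification in characteristic $p$. A general reference is \cite[Chapter IV]{Se}.

\subsection{Local monodromy and breaks}

A \emph{$G$-cover} over an algebraically closed field is a finite map $Y\to\Pone$ from a smooth projective curve, not necessarily connected, with an action of $G$ that makes it generically a $G$-torsor. Covers can be pushed forward along group homomorphisms. In particular, we regard an $H$-cover as a $G$-cover when $H\le G$. The coordinate on $\Pone$ is $t$, and $Y(\lambda t)$ denotes the pullback of $Y$ along $t\mapsto\lambda t$.

Fix compatible primitive $m$-th roots of unity $\zeta_m\in\overline\F_p$ for $p\nmid m$, and use the same symbols for their lifts to characteristic $0$. For a $p'$-element $c$ of order $m$, let $\Kum(c)$ be the $\gen c$-cover $x^m=t$, where $c$ acts by $x\mapsto\zeta_mx$. A cover has \emph{type $c$} at $a\in\Aone$ if over the completed local field at $a$ it is isomorphic to $\Kum(c)$ in the coordinate $t-a$. Type $c$ at $\infty$ is defined using the coordinate $t$.

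Write the absolute Galois group of $k((1/t))$ as $\Gamma=\Gamma^+\rtimes\overline{\gen\gamma}$, where $\Gamma^+$ is the wild inertia group and $\gamma$ multiplies $t^{1/m}$ by $\zeta_m$. The \emph{local monodromy} at $\infty$ of a $G$-cover over $k$ is a homomorphism $\rho\colon\Gamma\to G$, defined up to conjugacy. Its image, the \emph{inertia group}, is $I=P\rtimes\gen c$, where $P=\rho(\Gamma^+)$ is a $p$-group and $c=\rho(\gamma)$ is a $p'$-element. If $v$ is a uniformizer of the corresponding field extension, set $i_1=\infty$ and
\[ i_\sigma=\ord(\sigma v/v-1),\qquad
b(\sigma)=\frac1{|I|}\sum_{\tau\in I}\min(i_\sigma,i_\tau)\qquad(1\ne\sigma\in I). \]
The \emph{break} $b(\sigma)$ is the last index at which $\sigma$ lies in the upper ramification filtration. It is positive exactly when $\sigma\in P$. Given a strongly closed subgroup $T$, define
\[ u(\rho)=\max\{b(\sigma)\mid\sigma\in P\sminus1\},\qquad
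s(\rho)=\max\{b(\sigma)\mid\sigma\in P\sminus\calt\}. \]
Here and later, an empty maximum is $0$. We call $u(\rho)$ the \emph{top break}. Since the upper numbering passes to quotients, these numbers depend only on $\rho|_{\Gamma^+}$, and $s(\rho)$ is the top break of $\rho$ modulo $P\cap\calt$. For the same reason, the top break of a fibre product is the larger of the two top breaks.

By the Katz--Gabber theorem \cite{Ka}, each $\rho$ is the local monodromy at $\infty$ of an $I$-cover $\KG(\rho)$ that is \'etale over $\Gm$ and tame at $0$. Its quotient by $P$ is $\Kum(c)$.

\begin{Defi}
A \emph{tail} is a $G$-cover, over an algebraically closed field of characteristic $p$, that is \'etale over $\Aone$. Its local monodromy, inertia group, and top break are those at $\infty$.
\end{Defi}

\begin{Lem}\label{l:RH}
If a tail has inertia group $I\ne1$, then its top break $u$ is at least $1$. If $u=1$, then $I$ is a $p$-group all of whose nonidentity elements have break $1$.
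\end{Lem}

\begin{proof}
Let $C$ be a component, with group $H\ge I$. Set $n=|I|$ and $i=\max_{\sigma\ne1}i_\sigma$. Then $\sum_{\sigma\ne1}i_\sigma=nu-i$, so the Riemann--Hurwitz formula reads
\[ 2\,\genus(C)-2=|H|\bigl(u-1-(i+1)/n\bigr). \]
If $i=0$, then $u=0$ and the right side is less than $-2$. So $i\ge1$. If $u\le1$, the right side is at most $-2$, and equality forces $u=i=1$. Then $n=nu=\sum_\tau\min(1,i_\tau)=|P|$.
\end{proof}

\subsection{Abelian wild inertia}

Let $S$ be an abelian $p$-group, let $R$ be a perfect domain of characteristic $p$, and let $\W(R)$ be its ring of Witt vectors. Artin--Schreier--Witt theory gives an isomorphism, natural in $R$ and $S$,
\begin{equation}\label{e:ASW}
H^1\bigl(R((1/x)),S\bigr)\big/H^1(R,S)\;\cong\;
\bigoplus_{j>0,\ p\nmid j}\bigl(S\otimes\W(R)\bigr)\,x^j .
\end{equation}
For $S=\Z/p$ this is the reduced form of an Artin--Schreier equation, and the general case follows because both sides are exact in $S$.

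\begin{Lem}\label{l:param}
Let a $p'$-element $c$ of order $m$ act on an abelian $p$-group $S\ne1$, and set $x^m=t$. Call $(v,j)$ a \emph{parameter} if $0\ne v\in\Omega_1(S)\otimes k$, $1\le j\le m$, $p\nmid j$, and the class $vx^j$ is $c$-invariant. Then there is at least one parameter. If $c$ is not of Singer type on $S$, there are parameters $(v_1,j_1)$ and $(v_2,j_2)$ with $v_1,v_2$ linearly independent.
\end{Lem}

For a parameter $(v,j)$ and a scalar $a\ne0$, the class $avx^j$ defines an $\Omega_1(S)\rtimes\gen c$-cover. It is \'etale over $\Gm$, has quotient $\Kum(c)$, and has top break $j/m\le1$ at $\infty$.

\begin{proof}
Invariance means that $cv=\zeta^jv$, for a certain primitive $m$-th root of unity $\zeta$. The exponents $j\in\{1,\dots,m\}$ that occur in an irreducible summand of $\Omega_1(S)$ form an orbit under multiplication by $p$ modulo $m$. If a member of an orbit is divisible by $p$, then its quotient by $p$ is also a member. So each summand contributes a parameter. Unless there are two independent ones, $\Omega_1(S)$ is irreducible, say of order $q=p^n$, and the orbit is $\{j,pj,\dots,p^{n-1}j\}$. Then $(q-1)j=dm$ for an integer $d$, and $d<p$ since $p^{n-1}j\le m$. Hence $\zeta^j$ has order $(q-1)/\gcd(d,q-1)\ge(q-1)/(p-1)$.
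\end{proof}

\section{Covers over valued fields}\label{s:val}

In this section we attach three piecewise affine functions to a cover over a valued field, and determine how their slopes vary. We refer to \cite{BPR} for the structure of Berkovich curves.

\subsection{Skeleta and residue covers}

A \emph{valued field} will mean an algebraically closed field $K$, complete for a nonarchimedean absolute value with value group $\mathbb{R}_{>0}$, whose residue field has characteristic $p$. Its valuation ring is $\OK$. If $K$ has characteristic $p$, we identify the residue field with a subfield of $K$, chosen to contain any trivially valued subfield given in advance.

Absolute values extend along arbitrary field extensions. So if $\lambda_1,\dots,\lambda_n\in K$ are algebraically independent over a subfield $k$, then $K$ embeds, as an abstract field, in a valued field where $k$ is trivially valued and the $|\lambda_i|$ take any prescribed values. We call this \emph{revaluing}. It preserves branch points and local monodromy, since these are algebraic.

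Let $\eta_{a,r}$ be the point of the Berkovich line given by the disc $|t-a|\le r$. Inclusion of discs orders these points into a tree, with $\infty$ at the top and the points of $K$ at the bottom. At $\eta_{a,r}$ there is one upward direction, and the downward directions are the open discs of radius $r$ contained in $|t-a|\le r$.

Let $Y$ be a $G$-cover over $K$. We use semistable reduction in the form given in \cite[Theorem A and \S4]{ABBR}. There is a finite set of $K$-points, including $\infty$ and the branch points, whose convex hull $\Sigma$ can be divided into finitely many edges with the following properties. Over the open annulus or punctured disc belonging to an edge, $Y$ is a disjoint union of open annuli or punctured discs. Over an open disc disjoint from $\Sigma$, it is a disjoint union of open discs. This remains true when $\Sigma$ is enlarged or subdivided, so any point $\eta_{a,r}$ can be treated as a vertex and any direction as an edge.

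For an edge $e$, let $I_e$ be the stabilizer of an annulus above $e$, and set $n_e=|I_e|$. If $v$ is a coordinate on this annulus, then reducing the constant term of $\sigma v/v$ gives a character of $I_e$ with kernel
\[ Q_e=\{\sigma\in I_e\mid|\sigma v/v-1|<1\}. \]
A $p'$-element of $Q_e$ fixes the coordinate obtained by averaging $v$, and hence is trivial. So $Q_e$ is a $p$-group, and $I_e/Q_e$ is cyclic of order prime to $p$.

For a point $y$ above a vertex $\eta$, let $G_y$ be its stabilizer, let $C_y$ be its residue curve, and let $P_y$ be the kernel of the action of $G_y$ on $C_y$. Directions at $y$ correspond to closed points $z\in C_y$. A rational function whose reduction is a uniformizer at $z$ is a coordinate on a short annulus in that direction. For an adjacent edge $e$, we always choose the annulus above $e$ adjacent to $y$. Then
\[ P_y\le Q_e\le I_e\le G_y\le N_G(P_y). \]
The residue curve of the image of $y$ in $Y/P_y$ is a $G_y/P_y$-cover over the residue field, which we call the \emph{residue cover} at $\eta$. Its inertia group in the direction $e$ is $I_e/P_y$.

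We need the following standard facts. In (F2) and (F3), $K$ has characteristic $p$.
\begin{enumerate}[(F1)]
\item Analytic covers can be glued along open subsets, and a finite analytic cover of $\Pone$ is algebraic.
\item If $V$ is the residue cover at $\eta_{0,1}$, then the germ of $Y$ at $y$, modulo $P_y$, is isomorphic to $V_K$ over a neighbourhood of $\eta_{0,1}$. This holds because finite \'etale covers of a germ are determined by the extension of completed residue fields \cite[Theorem 3.4.1]{Be}, which here is unramified.
\item For a cover $V$ over $k\subseteq K$, the restriction of $V_K$ to the residue disc of $a\in\Pone(k)$ depends only on the local monodromy of $V$ at $a$. Two covers over $K$ with the same local monodromy at a $K$-point are isomorphic over a small disc about that point.
\item A connected Galois cover of an open disc, of degree prime to $p$ and branched at most at the centre, is obtained by extracting a root of the coordinate \cite[\S6.3]{Be}.
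\end{enumerate}

\subsection{Ramification functions}

Fix a strongly closed subgroup $T$. For $y$ above $\eta$, choose a rational function $w$ with $|w|_y=1$ whose reduction has nonzero differential. For $\sigma\in P_y$, set
\[ d_\sigma=-\log|\sigma w-w|_y>0,\qquad
b_\sigma=\sum_{\tau\in P_y}\min(d_\sigma,d_\tau), \]
so that $d_1=b_1=\infty$. Set $d_\sigma=0$ for $\sigma\notin P_y$. Note that $d_{\sigma\tau}\ge\min(d_\sigma,d_\tau)$. Define
\[ f(\eta)=\max_{\sigma\in P_y\sminus1}b_\sigma,\qquad
g(\eta)=\max_{\sigma\in P_y\sminus\calt}b_\sigma,\qquad
\delta(\eta)=\sum_{\sigma\in P_y\sminus1}d_\sigma . \]
Thus $0\le g\le f$. Also, $f(\eta)=0$ exactly when $P_y=1$, and $g(\eta)=0$ exactly when $P_y\subseteq\calt$. We write $r$ for the radius of a variable point of the line.

\begin{Lem}\label{l:edge}
The $d_\sigma$ do not depend on $w$, and are continuous and piecewise affine in $\log r$ along each closed edge. On an annulus with coordinate $v$ above an edge $e$, we have $P_y=Q_e$, $d_\sigma=-\log|\sigma v/v-1|$ for $\sigma\in I_e$, and
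\begin{equation}\label{e:diff}
\delta=\log r-\log|v\,dt/dv| .
\end{equation}
If $y$ lies above a vertex, $1\ne\sigma\in P_y$, and $h_\sigma=(\sigma w-w)\,dt/dw$, then on an initial segment of each direction at $y$,
\begin{equation}\label{e:h}
d_\sigma+\delta-\log r=-\log|h_\sigma| .
\end{equation}
\end{Lem}

\begin{proof}
First let $v$ reduce to a uniformizer at $z\in C_y$. For $\sigma\in P_y$ we have $|\sigma v/v-1|_y<1$, while $|dw/dv|_y=1$. So the linear term dominates in the Taylor expansion of $\sigma w-w$ in powers of $\sigma v-v$. Hence
\begin{equation}\label{e:taylor}
|\sigma w-w|=|dw/dv|\cdot|\sigma v-v|
\end{equation}
at $y$ and on an initial segment in the direction $z$. The same expansion applies at an interior point of an annulus, with $v$ any coordinate. This gives the independence of $w$, the formula for $d_\sigma$, and continuity at $y$ for $\sigma\in P_y$. If $\sigma\in I_e\sminus P_y$, then $\sigma$ moves the reduction of $v$, so $d_\sigma$ tends to $0$ at $y$. Logarithms of absolute values of meromorphic functions are piecewise affine, and hence so are the $d_\sigma$.

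To prove \eqref{e:diff}, set $n=n_e$. The norm $\pi=\prod_{\tau\in I_e}\tau v$ is a coordinate on the annulus downstairs, so $|\pi\,dt/d\pi|=r$. Write
\[ \Phi(X)=\prod_{\tau\in I_e}(X-\tau v)=\sum_{i=0}^nc_i(\pi)X^i . \]
For $0<i<n$, the function $\log|c_iv^{i-n}|$ of $\log|v|$ is convex and at most $0$, and its slopes are nonzero modulo $n$. So it is negative on the open annulus. Since $|dc_i/d\pi|\le|c_i/\pi|$ and $c_0=\pm\pi$, we get $|\sum_i(dc_i/d\pi)v^i|=1$. Differentiating $\Phi(v)=0$ now gives $|d\pi/dv|=|\Phi'(v)|=|v|^{n-1}e^{-\delta}$, which proves \eqref{e:diff}. Finally, \eqref{e:h} follows from \eqref{e:diff} and \eqref{e:taylor}.
\end{proof}

We subdivide $\Sigma$ so that all these functions are affine on each edge. Their slopes with respect to $\log r$ are written $f'(e)$, $g'(e)$, and $\delta'(e)$. Set
\[ \chi(e)=\delta'(e)-1+1/n_e . \]

\begin{Lem}\label{l:disc}
Let $D$ be an open disc of radius $r$ disjoint from $\Sigma$, with boundary point $\eta$. For $a\in D$ and $b>0$, the monodromy group of $Y$ over the disc $|t-a|<re^{-b}$ is conjugate to $P^b=\{\sigma\in P_y\mid b_\sigma>b\}$. Moreover,
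\[ f(\eta)=\inf\{b\mid P^b=1\},\quad g(\eta)=\inf\{b\mid P^b\subseteq\calt\},\quad
\delta(\eta)=\int_0^\infty\bigl(1-|P^b|^{-1}\bigr)\,db . \]
For the direction $e$ of $D$, we have $I_e=P_y$ and $\chi(e)=0$. Also, $f'(e)=1$ if $f(\eta)>0$, and $g'(e)=1$ if $g(\eta)>0$.
\end{Lem}

\begin{proof}
Identify a component above $D$ with the disc $|v|<1$. For $1\ne\sigma\in I_e$, the function $\sigma v-v$ has no zero, so its absolute value is constant and less than $1$. Thus $I_e=P_y$, and the constant is $e^{-d_\sigma}$. Take $v=0$ above $a$. The stabilizer of the disc $|v|<e^{-d}$ is $\{\sigma\mid d_\sigma>d\}$. Since $\prod_\tau\tau v$ is a coordinate on $D$, the image of this disc has radius $re^{-b}$, where $b=\sum_\tau\min(d,d_\tau)$. This proves the first claim and the formulas for $f$ and $g$. The formula for $\delta$ follows by substituting $d$ for $b$ in the integral. Applying the formulas at points of $D$ gives the slopes of $f$ and $g$. Finally, $dt/dv$ has no zero, so $\chi(e)=0$ by \eqref{e:diff}.
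\end{proof}

It follows that $f$ and $\delta$ are unchanged when $Y$ is divided by a normal $p'$-subgroup, and that the function $f$ of a fibre product is the maximum of those of the factors. If two torsors under an abelian group have different values of $f$ at a point, then their sum has the larger value.

\begin{Prop}\label{p:var}
Let $\eta$ be a vertex with upward edge $e_+$. Sums below are over all downward directions $e$ at $\eta$.
\begin{enuma}
\item If $\varphi\in\{f,g\}$ and $\varphi(\eta)>0$, then $\varphi'(e_+)-1\ge\sum_e(\varphi'(e)-1)$.
\item $\displaystyle\chi(e_+)=\sum_e\chi(e)+\frac{2\,\genus(C_y)}{|G_y|}
+2\Bigl(\frac1{n_{e_+}}-\frac1{|G_y|}\Bigr)\ge\sum_e\chi(e)$.
\item For $\sigma\in Q_{e_+}\sminus P_y$, the slope of $b_\sigma$ on $e_+$ is the break of $\sigma P_y$ in the residue cover at $\infty$. If $P_y=1$, then $\delta'(e)=-\frac1{n_e}\sum_{\sigma\in I_e\sminus1}i_\sigma$ for each downward $e$, with $i_\sigma$ computed in the residue cover.
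\item Assume $K$ has characteristic $p$, and let $\rho$ be the local monodromy of $Y$ at $\infty$. On the edge $e$ ending at $\infty$, we have $I_e=\rho(\Gamma)$, $f'(e)=u(\rho)$, and $g'(e)=s(\rho)$. If $Y$ is defined over the residue field, then $f=u(\rho)\log r$ and $g=s(\rho)\log r$ at $\eta_{0,r}$ for all $r\ge1$.
\end{enuma}
\end{Prop}

\begin{proof}
There are $|G_y|/n_e$ directions at $y$ above a direction $e$, and each multiplies lengths by $n_e$. So for a function on the line, the sum of its outward slopes at $y$ is $|G_y|$ times the sum at $\eta$.

\step{(a)} It suffices to treat $g$, since $f$ is the case $T=1$. Set $Z=P_y\cap\calt$. Near $y$, the largest $d_\sigma$ with $\sigma\notin\calt$ is attained in $P_y$, and exceeds $d_\tau$ for all $\tau\notin P_y$. If $\sigma$ maximizes $d_\sigma$ in its coset $\sigma Z\neq Z$, then $d_{\sigma\tau}=\min(d_\sigma,d_\tau)$ for $\tau\in Z$. Hence near $y$,
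\[ g=\delta-\sum_{\tau\in Z\sminus1}d_\tau+\max_{\sigma\in P_y\sminus Z}\ \sum_{\tau\in Z}d_{\sigma\tau}. \]
By \eqref{e:h}, $g-\log r$ is therefore the maximum of the functions $-\log|H_\sigma|$, where
\[ H_\sigma=\prod_{\tau\in Z}h_{\sigma\tau}\Big/\prod_{\tau\in Z\sminus1}h_\tau . \]
Choose $\sigma$ attaining the maximum at $y$. The outward slopes of $\log|H_\sigma|$ add up to $0$, since a principal divisor on $C_y$ has degree $0$. So those of $g-\log r$ have nonnegative sum, which is the assertion.

\step{(b)} Let $\omega$ be the nonzero differential on $C_y$ obtained by reducing a scalar multiple of $dt$. By \eqref{e:diff}, $\chi(e)=-\ord_z(\omega)/n_e$ if $z$ lies above a downward direction $e$. Likewise, $\chi(e_+)=(\ord_z(\omega)+2)/n_{e_+}$ if $z$ lies above $e_+$. Now use $\sum_z\ord_z(\omega)=2\,\genus(C_y)-2$.

\step{(c)} Let $v$ reduce to a uniformizer at a point of $C_y$. For $\sigma\notin P_y$ fixing that point, $d_\sigma=-i_\sigma\log|v|$ near $y$. The number $i_\sigma$ is the same on $C_y$ as on the residue cover, since the map between them is purely inseparable. For $\tau\in P_y$, $d_\tau$ stays away from $0$. Both formulas now follow from the definitions.

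\step{(d)} If $v$ is a uniformizer at a point above $\infty$, then $d_\sigma+i_\sigma\log|v|$ is constant for small $|v|$. If $Y$ and $v$ are defined over the residue field, then it is $0$ for all $|v|<1$, and $r=|v|^{-n_e}$.
\end{proof}

\subsection{Consequences for residue covers}

\begin{Lem}\label{l:res}
Assume $f(\eta)=0$. Let $D\subseteq\Pone$ be an open disc with boundary point $\eta$, and let $a$ be the corresponding point of the residue line.
\begin{enuma}
\item If $D$ contains no branch point, then the residue cover is \'etale over $a$.
\item Assume $K$ has characteristic $0$ and $D$ contains exactly one branch point. Then $Y$ has type $c$ there for some $p'$-element $c$, and the residue cover has type $c$ at $a$.
\end{enuma}
\end{Lem}

\begin{proof}
After a change of coordinate, $D$ is a downward direction $e$. On an edge ending at a $K$-point of $D$ with ramification index $n$, the function $\delta$ is constant, so $\chi=-1+1/n$. By Proposition \ref{p:var}(b) and induction up the tree, $\chi(e)\ge0$ in case (a), and $\chi(e)>-1$ in case (b). On the other hand, Proposition \ref{p:var}(c) gives
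\[ \chi(e)=-1+\Bigl(1-\sum_{\sigma\in I_e\sminus1}i_\sigma\Bigr)\Big/n_e . \]
So $n_e=1$ in case (a). In case (b), all $i_\sigma$ vanish, and $f=0$ on $e$. Repeating the argument at the lower end of $e$, we find that $f=0$ all the way to the branch point. At each intermediate vertex the residue cover is tame with at most two branch points, and so is a Kummer cover. Hence the type is the same along the whole segment.
\end{proof}

A \emph{side direction} of a vertical segment is a downward direction at an interior point that does not lie in the segment.

\begin{Lem}\label{l:convex}
\begin{enuma}
\item Assume $f>0$ on an edge $e$, $f'(e)<1$, and $f$ vanishes near each $K$-point below $e$. Then there is a vertex $\xi$ below $e$ with $f(\xi)=0$, at which the upward slope of $f$ lies in $(0,1)$.
\item If no branch point lies below $e$, then $\chi(e)\ge0$. If also $f>0$ on $e$, then $f'(e)\ge1$.
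\item On a vertical segment whose side directions contain no branch points, $f$ and $\delta$ are convex functions of $\log r$.
\end{enuma}
\end{Lem}

\begin{proof}
If $f$ is positive at the lower end of the edge in (a), then Proposition \ref{p:var}(a) gives a downward edge there with slope less than $1$. It lies in $\Sigma$ by Lemma \ref{l:disc}. Since $\Sigma$ has finitely many edges, this proves (a).

In (b), $\chi(e)\ge0$ by Proposition \ref{p:var}(b). If $f'(e)<1$, then by (a), Lemma \ref{l:res}(a), and Proposition \ref{p:var}(c), some residue cover is a tail with top break in $(0,1)$. This contradicts Lemma \ref{l:RH}.

In (c), convexity of $f$ is automatic at its zeros, and elsewhere follows from (b) and Proposition \ref{p:var}(a). If $e_-$ and $e_+$ are consecutive edges of the segment, then Proposition \ref{p:var}(b) can be rewritten as
\begin{equation}\label{e:deltaconv}
\delta'(e_+)-\delta'(e_-)=\sum_{e\text{ side}}\chi(e)+\frac{2\,\genus(C_y)}{|G_y|}
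+\Bigl(\frac1{n_{e_+}}-\frac1{|G_y|}\Bigr)+\Bigl(\frac1{n_{e_-}}-\frac1{|G_y|}\Bigr).
\end{equation}
All terms on the right are nonnegative.
\end{proof}

\begin{Lem}\label{l:integral}
Let $Y$ be a tail over a valued field $K$, with inertia group $I$. Assume that $f(\eta_{0,1})=0$, and that $\delta$ is affine on the ray from $\eta_{0,1}$ to $\infty$. Then the $I$-torsor over $K((1/t))$ defined by $Y$ comes from an $I$-torsor over $\OK((1/t))$.
\end{Lem}

\begin{proof}
All terms in \eqref{e:deltaconv} vanish at each interior vertex of the ray. In particular, $\chi=0$ in all side directions. By Proposition \ref{p:var}(b) and induction down the tree, $\genus(C_y)=0$ and $G_y=I_{e_+}$ at every vertex in the disc $|t|>1$. So in a component of $Y$ above this disc, every vertex has genus $0$ and a unique upward edge. Also, the ray has a single preimage in the component, since $G_y=I_{e_-}$ along it. Thus the component has no loops, no points of positive genus, and one boundary end. It is therefore an open disc $|v|<1$, with a single point $v=0$ above $\infty$, and its stabilizer is $I$.

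The functions $1/t$ and $\sigma v-v$, for $1\ne\sigma\in I$, lie in $\OK[[v]]$ and vanish only at $v=0$. Their absolute values tend to $1$ at the boundary, because $f(\eta_{0,1})=0$. So each is a power of $v$ times a unit of $\OK[[v]]$. Hence $\OK((v))$ is an $I$-Galois extension of $\OK((1/t))$.
\end{proof}

\section{Construction of tails}\label{s:constr}

We first produce covers of $\Gm$ with small breaks, by reduction from characteristic $0$. We then show how to change the local monodromy of a tail.

\subsection{Covers with small breaks}

\begin{Prop}\label{p:slow}
Let $c$ be a $p'$-element of a finite group $H$, with $c\notin O_{p'}(H)$. Then there is an $H$-cover in characteristic $p$ that is \'etale over $\Gm$, has type $c$ at $0$, and has top break in $(0,1)$ at $\infty$.
\end{Prop}

\begin{proof}
The normal closure of $c$ has order divisible by $p$, so some element of order $p$ is a product of conjugates of $c$. By Riemann's existence theorem, there is an $H$-cover over a valued field of characteristic $0$ that has type $c$ at points $a_1,\dots,a_n$, has ramification index $p$ at $\infty$, and is \'etale elsewhere. We choose the $a_i$ in $\OK$ with distinct residues.

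The function $f$ vanishes near the $a_i$, and is a positive constant near $\infty$. Let $\xi$ be a vertex given by Lemma \ref{l:convex}(a). By Lemma \ref{l:convex}(c), all slopes of $f$ above $\eta_{0,1}$ are at most $0$. So $\xi$ is not on the closed ray above $\eta_{0,1}$, and at most one $a_i$ lies below it. The residue cover at $\xi$ has top break in $(0,1)$ at $\infty$, so it is not a tail by Lemma \ref{l:RH}. By Lemma \ref{l:res}, it has exactly one finite branch point, which is of type $c$.
\end{proof}

\subsection{Lifting through normal subgroups of order prime to $p$}

Let $N$ be a normal $p'$-subgroup of a finite group $M$. A \emph{lift} of an $M/N$-cover is an $M$-cover together with an identification of its quotient by $N$ with the given cover.

Let $E$ be a connected cover of an annulus or of a local field, with group $Q\rtimes\gen{c_0}\le M$, where $Q$ is a $p$-group and $E/Q=\Kum(c_0)$. Let $\nu\in C_N(Q)$, and let $m$ be prime to $p$ and divisible by the orders of $c_0$ and $\nu c_0$. Adjoining $t^{1/m}$ to $E$ gives a $Q\rtimes\Z/m$-cover. Push it forward along the homomorphism to $M$ that is the identity on $Q$ and sends the generator to $\nu c_0$. The result $E^\nu$ is a lift of $E/N$, which we call a \emph{variant} of $E$.

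Over $k((t))$ or $k((1/t))$, every lift of $E/N$ is a variant. Indeed, by Sylow's theorem the two local monodromies agree on wild inertia after conjugating by an element of $N$. Their values at $\gamma$ then differ by an element of $N$ that normalizes $Q$, and hence centralizes it.

\begin{Lem}\label{l:lift}
Let $V^0$ be an $M$-cover over $k$, and fix a lift of $V^0/N$ over $k((t))$. Then it extends to a lift $V$ of $V^0/N$ which is isomorphic to $V^0$, as a lift, over the completed local field at each point of $\Gm$.
\end{Lem}

\begin{proof}
Over $k((t))$, the cover $V^0$ is induced from a connected $Q\rtimes\gen{c_0}$-cover $E$, and the given lift is a variant $E^\nu$. Set $c=\nu c_0$, $L=\gen{c,c_0}$, and $L_1=L\cap C_N(Q)$. Then $L$ is a $p'$-group and $L/L_1$ is cyclic. By Grothendieck's description of the prime-to-$p$ fundamental group \cite[XIII]{SGA}, there is an $L$-cover $Z$ over $k$, \'etale outside $\{0,1,\infty\}$, of type $c$ at $0$ and type $c_0$ at $\infty$, with inertia group in $L_1$ at $1$.

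Take a valued field $K\supseteq k$ and $\varpi\in K$ with $0<|\varpi|<1$. Regard $E$ as a cover of the disc $|t|<1$. The covers $E/(\gen{c_0}\cap L_1)$ and $Z(t/\varpi)$ have the same Kummer quotient, with group $L/L_1$. Their fibre product over it is a $Q\rtimes L$-cover of the disc, and so gives a lift of $V^0_K/N$ there. This lift is $E^\nu$ at $0$, and is isomorphic to $V^0_K$ on the annulus $|\varpi|<|t|<1$. Glue it to $V^0_K$ along the annulus. We obtain a global lift $V^1$ with the required local behaviour, except for one new branch point at $t=\varpi$.

Now revalue so that $|\varpi|>1$. Since $V^1/N$ is defined over $k$, we have $f(\eta_{0,1})=0$, and the residue cover $V$ of $V^1$ is a lift of $V^0/N$. Over the residue disc of a finite point $a$, the cover $V^0_K/N$ is a union of discs, and $V^1$ is an $N$-cover of these, branched at most at their centres. By (F4), $V^1$ is obtained there by extracting roots of coordinates defined over the residue field. So $V$ and $V^1$ define the same lift at $a$. Finally, $V$ descends to $k$, since the prime-to-$p$ fundamental group of a curve is invariant under extensions of algebraically closed fields \cite[XIII]{SGA}.
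\end{proof}

The next proposition says that a deformation of the local monodromy of a tail comes from a new tail, even when the deformation is given only modulo a normal $p'$-subgroup.

\begin{Prop}\label{p:graft}
Let $M\le G$, and let $N\nsg M$ have order prime to $p$. Let $V$ be a $G$-tail over $k$ with local monodromy $\rho\colon\Gamma\to M$. Let $\rho^0\colon\Gamma\to M$ agree with $\rho$ on $\Gamma^+$ and modulo $N$. Let $X$ be an $M$-cover over a valued field $K\supseteq k$, \'etale over $\Gm$. Assume that $f(\eta_{0,1})=0$ for $X$, and that its residue cover there has local monodromy $\rho^0$ at $\infty$. Then there is a $G$-tail over $K$ whose local monodromy takes values in $M$ and agrees modulo $N$ with that of $X$ at $\infty$.
\end{Prop}

\begin{proof}
Divide the ray above $\eta_{0,1}$ into edges as in Section \ref{s:val}, for the cover $X$. By (F2) and (F3), on a thin annulus $1<|t|<1+\varepsilon$ the cover $V_K$ is induced from a variant of $X$. A variant is defined over the whole annulus of an edge, and on the last edge it extends to a finite cover above $\infty$. So by (F1), it suffices to prove the following claim.

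\emph{Let $\eta$ be an interior vertex of the ray, between edges $e_-$ and $e_+$. Then each variant of $X$ above $e_-$ extends to an \'etale $M$-cover across $\eta$ and all side directions at $\eta$, which is a variant of $X$ above $e_+$.}

Rescale so that $\eta=\eta_{0,1}$. Let $E^\nu$ be the given variant, and let $y\in X$ be the upper end of the annulus $E$. Set
\[ P=P_y,\qquad N_1=C_N(P),\qquad M_1=N_1G_y,\qquad H=M_1/P. \]
Note that $\nu\in N_1$, and that $N_1$ embeds as a normal subgroup of $H$. Since $P\cap N_1=1$, the group $M_1$ is the fibre product of $H$ and $M_1/N_1$ over $H/N_1$. Near $\eta$, regard $X$ as an $M_1$-cover $X_1$. Let $V^0$ be its residue cover, regarded as an $H$-cover. Then $X_1/P\cong V^0_K$ near $\eta$ by (F2).

Apply Lemma \ref{l:lift} to $V^0$ and its variant by $\nu$ at $0$. This gives a lift $V^1$ of $V^0/N_1$. The fibre product of $V^1_K$ and $X_1/N_1$ over $V^0_K/N_1$ is an \'etale $M_1$-cover $X_2$ of a neighbourhood of $\eta$. We can take this neighbourhood to be the complement of finitely many closed discs in distinct directions. By (F3), $X_2$ agrees with $E^\nu$ on a thin annulus in $e_-$. For the same reason, it agrees with $X_1$ on a thin annulus in each side direction, so we can use $X$ to fill in the missing side discs.

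At $\infty$, the lift $V^1$ is a variant of $V^0$ by some $\nu'\in N_1$ that centralizes $Q_{e_+}/P$. Then $[\nu',Q_{e_+}]\le P\cap N=1$. So on a thin annulus in $e_+$, the cover $X_2$ is the variant of $X$ by $\nu'$. This proves the claim.
\end{proof}

\begin{Lem}\label{l:enlarge}
Let $P\le G$ be a $p$-subgroup, and let $c\in N_G(P)$ be a $p'$-element. Assume there is a tail with local monodromy $\rho\colon\Gamma\to P\rtimes\gen c$, where $\rho(\gamma)=c$. Let $B\le C_G(P)$ be normalized by $c$, with $B\cap P=1$, and assume that $[B,c]$ has order divisible by $p$. Then there are a $p$-subgroup $1\ne P'\le B$, a $p'$-element $c'\in Bc$ normalizing $P'$, and a tail with local monodromy in $(P\times P')\rtimes\gen{c'}$ that sends $\gamma$ to $c'$. On wild inertia, its component in $P$ is $\rho$, and its component in $P'$ has top break in $(0,1)$.
\end{Lem}

\begin{proof}
In the abstract semidirect product $H=B\rtimes\gen c$, we have $c\notin O_{p'}(H)$. Let $Z$ be the $H$-cover given by Proposition \ref{p:slow}. Then $Z/B=\Kum(c)$, so its inertia group at $\infty$ is $P'\rtimes\gen{c'}$ with $1\ne P'\le B$ and $c'\in Bc$. For $0<|\varpi|<1$, form the fibre product of $\KG(\rho)$ and $Z(\varpi t)$ over $\Kum(c)$, and push it forward along $(P\times B)\rtimes\gen c\to G$. Near $\eta_{0,1}$, the cover $Z(\varpi t)$ is induced from $\Kum(c)$ by (F3). So the residue cover of the fibre product is $\KG(\rho)$. Now apply Proposition \ref{p:graft} with $N=1$.
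\end{proof}

\section{Balanced families and bad tails}\label{s:bal}

Fix a finite group $G$ and a strongly closed subgroup $T\le S\in\sylp G$. A normal subgroup of $G$ with Sylow subgroup $T$ meets the $p$-local subgroups in a family of the following kind. We show that tails control the passage back from such a family to a normal subgroup.

\begin{Defi}\label{d:bal}
A \emph{balanced family} for $T$ assigns to each nontrivial $p$-subgroup $Q\subseteq\calt$ a subgroup $\Theta(Q)\nsg N_G(Q)$, compatibly with conjugation, such that
\begin{enuma}
\item the set of $p$-elements of $\Theta(Q)$ is $N_G(Q)\cap\calt$; and
\item $\Theta(Q)\cap N_G(Q')=\Theta(Q')\cap N_G(Q)$ whenever $1\ne Q'\nsg Q$.
\end{enuma}
A subgroup $Q\rtimes\gen c$, with $Q$ as above and $c$ a $p'$-element, is \emph{negligible} if it lies in $\Theta(Q)$.
\end{Defi}

Fix a balanced family for the rest of the section.

\begin{Defi}
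A tail with local monodromy $\rho\ne1$ is \emph{bad} if either $0<s(\rho)<1$, or $s(\rho)=0$ and its inertia group is not negligible. For a cover over a valued field, an edge $e$ on which $f>0$ is \emph{bad} if either $g>0$ on $e$ and $g'(e)<1$, or $g=0$ on $e$ and $I_e$ is not negligible.
\end{Defi}

By Lemma \ref{l:RH}, a bad tail has top break greater than $1$. By Lemma \ref{l:disc}, directions leaving $\Sigma$ are not bad. Neither is an edge ending at a $K$-point that is not a branch point, since $f=0$ on it.

\begin{Lem}\label{l:descent}
Let $e$ be a bad edge whose lower end is a vertex $\eta$.
\begin{enuma}
\item If $f(\eta)>0$, then some downward edge at $\eta$ is bad.
\item If $f(\eta)=0$ and no branch point lies below $\eta$, then the residue cover at $\eta$ is a bad tail with top break $f'(e)$.
\end{enuma}
\end{Lem}

\begin{proof}
Point (b) follows from Lemma \ref{l:res}(a) and Proposition \ref{p:var}(c). If $g(\eta)>0$, then (a) follows from Proposition \ref{p:var}(a).

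So assume $g(\eta)=0<f(\eta)$, that is, $1\ne P_y\subseteq\calt$. Suppose that no downward edge $e'$ at $\eta$ is bad. Then $g=0$ on each $e'$, since otherwise its slope would be negative. Hence
\[ I_{e'}\le\Theta(Q_{e'})\cap N_G(P_y)\le\Theta(P_y). \]
So the residue cover, pushed forward to $N_G(P_y)/\Theta(P_y)$, is a tail. By Proposition \ref{p:var}(c) and Definition \ref{d:bal}(a), its top break is $g'(e)<1$. By Lemma \ref{l:RH}, its inertia group is trivial, so $I_e\le\Theta(P_y)$. Thus $Q_e\subseteq\calt$, and $I_e\le\Theta(Q_e)$ by Definition \ref{d:bal}(b). This contradicts the assumption that $e$ is bad.
\end{proof}

\begin{Prop}\label{p:nobad}
Assume there are no bad tails.
\begin{enuma}
\item $T$ is a Sylow $p$-subgroup of $\gen{T^G}$.
\item If $T=S\ne1$ is abelian, then $N_G(S)\cap O^{p'}(G)\le\Theta(S)$.
\end{enuma}
\end{Prop}

\begin{proof}
Let $1\ne c\in\gen{T^G}$, and write $c$ as a product of $n$ elements of $\calt\sminus1$. By Riemann's existence theorem, there is a $G$-cover over a valued field of characteristic $0$ with these elements as branch cycles at points $a_1,\dots,a_n$, and with inertia group $\gen c$ at $\infty$. Choose the $a_i$ in $\OK$ with distinct residues. By Lemma \ref{l:res}(b), $f>0$ on the segment from each $a_i$ up to and including $\eta_{0,1}$. The edges ending at the $a_i$ are not bad, since their groups are $p$-subgroups contained in $\calt$.

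Suppose $e$ is an edge on the ray above $\eta_{0,1}$, with $f>0$ on $e$ and on the part of the ray below it. We claim that $e$ is not bad. Otherwise, Lemma \ref{l:descent}(a) gives a path of bad edges from $e$ down to a vertex where $f=0$. No $a_i$ lies below that vertex, so Lemma \ref{l:descent}(b) gives a bad tail.

\step{(a)} Suppose $c$ is a $p$-element not in $\calt$. By Lemma \ref{l:res}(b), applied to discs about $\infty$, we have $f>0$ on the whole ray. On the last edge, $g$ is a positive constant. So that edge is bad, contrary to the claim. Thus $S\cap\gen{T^G}=T$.

\step{(b)} Here $g=0$ for every cover. Since $S\le\Theta(S)$, it suffices to show that each $p'$-element $1\ne c\in N_G(S)\cap O^{p'}(G)$ lies in $\Theta(S)$. Take the above cover with type $c$ at $\infty$. Then $f=0$ near $\infty$. Let $\eta$ be the lowest point of the ray where $f=0$, and let $V$ be the residue cover there. By Lemma \ref{l:res}, $V$ is \'etale over $\Gm$ and has type $c$ at $\infty$. It is wildly ramified at $0$, say with top break $u_0>0$, and its inertia group there is negligible by the claim.

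By Lemma \ref{l:param}, there is $\rho\colon\Gamma\to S\rtimes\gen c$ with $\rho(\gamma)=c$ and $u(\rho)>0$. Over a valued field of characteristic $p$, choose $0<|\varpi|<1$. Glue $V(t/\varpi)$ to $\KG(\rho)$ along the annulus $|\varpi|<|t|<1$, where both are induced from $\Kum(c)$. The resulting cover is \'etale over $\Gm$.

Revalue so that $|\varpi|>1$. By (F3) and Proposition \ref{p:var}(d), $f(\eta_{0,r})$ equals $u_0\log(|\varpi|/r)$ for small $r$, and $u(\rho)\log r$ for large $r$. By convexity it is bounded below by both expressions, and so is positive for all $r$. Suppose the top edge were bad. No side direction is bad, by Lemma \ref{l:descent}. So the path of bad edges would follow the line down to $0$, whereas the inertia group at $0$ is negligible. Hence $\rho(\Gamma)$ is negligible, and $c\in\Theta(S)$ by Definition \ref{d:bal}(b).
\end{proof}

Top breaks lie in $\frac1{|G|}\Z$. So if there are bad tails, we can choose one whose top break is smallest, among bad tails over all fields. We call such a tail \emph{minimal}.

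\begin{Prop}\label{p:minimal}
Let $Y$ be a minimal bad tail, defined over a valued field, with top break $u$. Then there is a vertex $\xi$ with $f(\xi)=0$, such that on the ray from $\xi$ to $\infty$, the function $f$ is affine of slope $u$, and $g$ and $\delta$ are convex.
\end{Prop}

\begin{proof}
By Lemma \ref{l:descent}, from each bad edge there is a path of bad edges down to a vertex whose residue cover is a bad tail. By minimality and the convexity of $f$, each bad edge therefore has $f'\ge u>1$.

The edge ending at $\infty$ is bad and has $f'=u$, by Proposition \ref{p:var}(d). Let $\xi$ be the end of a path of bad edges starting there. By convexity, $f'=u$ along the whole path. Then Proposition \ref{p:var}(a) and Lemma \ref{l:convex}(b) show that every side direction has $f'=1$, and so is not bad. Thus at an interior vertex where $g>0$, every side direction has $g'\ge1$. Hence $g$ is convex there by Proposition \ref{p:var}(a), and it is automatically convex at its zeros. Convexity of $\delta$ was shown in Lemma \ref{l:convex}(c).
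\end{proof}

\section{Direct factors of fusion systems}\label{s:prod}

We now prove Theorem \ref{ThA}. The product decomposition is used to rescale the part of a local monodromy that lies in $T$, while keeping fixed the part that lies in $U$.

\begin{proof}[Proof of Theorem \ref{ThA}]
We argue by induction on $|G|$. By symmetry, it suffices to prove that $T\in\sylp{\gen{T^G}}$. The last statement then follows, since the two normal closures intersect in a $p'$-group. If some $1\ne Q\le T$ is normal in $G$, we apply induction to $G/Q$. So assume that $N_G(Q)<G$ for each nontrivial $p$-subgroup $Q\subseteq\calt$.

We construct a balanced family in Step 1. In Steps 2 and 3 we show that it has no bad tails. The theorem then follows from Proposition \ref{p:nobad}(a).

\step{Step 1:} Let $\calu$ be the union of the conjugates of $U$. For a nontrivial $p$-subgroup $Q\subseteq\calt$, set
\[ M_Q=N_G(Q),\qquad A_Q=\gen{M_Q\cap\calt},\qquad B_Q=\gen{M_Q\cap\calu}. \]
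After conjugation, $Q\le T$ and $N_T(Q)\times U\in\sylp{M_Q}$. By induction, $N_T(Q)\in\sylp{A_Q}$ and $U\in\sylp{B_Q}$. Thus $A_Q\cap B_Q$ is a $p'$-group. Also, $B_Q\le C_G(Q)$. Define $\Theta(Q)$ by
\[ \Theta(Q)/A_Q=O_{p'}(M_Q/A_Q). \]
Condition (a) of Definition \ref{d:bal} is clear. We claim that
\begin{equation}\label{e:star}
\parbox{0.8\textwidth}{if $L\le M_Q$ and $B_Q\le L\Theta(Q)$, then $\Theta(Q)$ contains each normal subgroup $J$ of $L$ whose $p$-elements lie in $\calt$.}
\end{equation}
Let bars denote images modulo $\Theta(Q)$. Then $O_{p'}(\overline M_Q)=1$ and $\overline B_Q=O^{p'}(\overline M_Q)$. The group $\overline J$ is a $p'$-group normalized by $\overline B_Q$. So $[\overline J,\overline B_Q]\le O_{p'}(\overline B_Q)=1$. The centralizer of $\overline B_Q$ is normal in $\overline M_Q$ and has a central Sylow $p$-subgroup, so it is a $p$-group. Thus $\overline J=1$, proving \eqref{e:star}.

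Now let $1\ne Q'\nsg Q$, and set $L=M_Q\cap M_{Q'}\ge C_G(Q)$. Then $B_Q\le L$. Since $Q\le A_{Q'}$, the group $Q$ centralizes $B_{Q'}$ modulo the $p'$-group $A_{Q'}\cap B_{Q'}$. By the Frattini argument,
\[ B_{Q'}\le C_G(Q)\,(A_{Q'}\cap B_{Q'})\le L\,\Theta(Q'). \]
So \eqref{e:star} applies to $L$ for both $Q$ and $Q'$, and gives $\Theta(Q)\cap L=\Theta(Q')\cap L$. Thus $\Theta$ is a balanced family.

\step{Step 2:} Suppose there is a bad tail. Let $\rho$ be the local monodromy of a minimal one, with image $P\rtimes\gen c$, where $c=\rho(\gamma)$, and with top break $u>1$. We show that it can be chosen with $s(\rho)>0$.

If $s(\rho)=0$, then $P\subseteq\calt$ and $c\notin\Theta(P)$. By \eqref{e:star}, applied to $L=B_P\gen c$, the normal subgroup $[B_P,c]\gen c$ of $L$ is not a $p'$-group. So Lemma \ref{l:enlarge} applies with $B=B_P$. We have $P'\subseteq\calu$, and hence $(P\times P')\cap\calt=P$. The new tail therefore has top break $u$ and has $0<s<1$. It is again a minimal bad tail.

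\step{Step 3:} Assume now that $s=s(\rho)$ lies in $(0,1)$. Since $u>s$, the subgroup $Q=P\cap\calt$ is nontrivial. Set $M=M_Q$ and $N=A_Q\cap B_Q$. Then $\rho(\Gamma)\le M$. Choose a Sylow $p$-subgroup of $M$ that contains $P$. It is the direct product of its intersections with $A_Q$ and $B_Q$. Let $P_1$ and $P_2$ be the projections of $P$ to these factors.

Since $A_QB_Q/N=A_Q/N\times B_Q/N$ and $c$ normalizes $P$, it normalizes $N(P_1\times P_2)$. By Sylow's theorem, some $c_0\in Nc$ normalizes $P_1\times P_2$. This is a $p'$-element that normalizes $P_1$ and $P_2$, and it acts on $P$ as $c$ does. Let $\rho^0$ agree with $\rho$ on $\Gamma^+$ and send $\gamma$ to $c_0$. Let $\rho_i\colon\Gamma\to P_i\rtimes\gen{c_0}$ be its projections. The kernel of $P\to P_2$ is $Q$, so $u(\rho_2)=s$, and hence $u(\rho_1)=u$.

Over a valued field, choose $\lambda$ with $0<|\lambda-1|<1$, and form the $M$-cover
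\[ X=\KG(\rho_1)(\lambda t)\times_{\Kum(c_0)}\KG(\rho_2). \]
Here the Kummer quotients are identified using a root of $\lambda$ congruent to $1$. The residue cover of $X$ at $\eta_{0,1}$ has local monodromy $\rho^0$. By Proposition \ref{p:graft}, there is a tail $Y$ whose local monodromy agrees with that of $X$ modulo $N$. A $p$-element of $M$ lies in $\calt$ exactly when it lies in $A_Q$, and this can be tested modulo $N$. So $Y$ has the same invariants $u$ and $s$, and is a minimal bad tail.

Revalue so that $|\lambda|<1$. By (F3), Lemma \ref{l:disc}, and Proposition \ref{p:var}(d), for large $r$ the functions of $Y$ are
\[ f=u\log(|\lambda|r),\qquad g=s\log r. \]
Let $\xi$ be as in Proposition \ref{p:minimal}. Since $f$ is affine above $\xi$ and $f(\xi)=0$, the radius of $\xi$ is $1/|\lambda|$. Since $g$ is convex above $\xi$, we get
\[ g(\xi)\ge s\log(1/|\lambda|)>0=f(\xi). \]
This is impossible, since $g\le f$. So there are no bad tails.
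\end{proof}

\begin{proof}[Proof of Corollary \ref{CrB}]
If $\calf_S(G)=\calf_1\times\calf_2$ over $S=S_1\times S_2$, then each $S_i$ is strongly closed. By Theorem \ref{ThA}, $S_i$ is a Sylow subgroup of $G_i=\gen{S_i^G}$. So $G_1\cap G_2\le O_{p'}(G)=1$ and $G_1G_2=O^{p'}(G)=G$. Thus $G=G_1\times G_2$, and $\calf_i=\calf_{S_i}(G_i)$.
\end{proof}

\section{Automizers of abelian Sylow subgroups}\label{s:ab}

In the proof of Theorem \ref{ThC}, we introduce two parameters into the local monodromy of a minimal bad tail, and show that a translation of the line cannot absorb both of them.

\begin{proof}[Proof of Theorem \ref{ThC}]
Replacing $G$ by $O^{p'}(G)$ does not change the groups $O^{p'}(C_G(Q))$, so assume $G=O^{p'}(G)$. Let $R\nsg N_G(S)$ be generated by the subgroups and elements listed in the theorem. In Step 1 we construct a balanced family for $T=S$ with $\Theta(S)=R$. In Steps 2--4 we show that it has no bad tails. Then $R=N_G(S)$ by Proposition \ref{p:nobad}(b).

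\step{Step 1:} For $1\ne Q\le S$, set
\[ \Theta(Q)=O^{p'}(C_G(Q))\cdot\bigl(R\cap N_G(Q)\bigr). \]
Since $S$ is abelian, $O^{p'}(C_G(Q))=O^{p'}(N_G(Q))$. So $\Theta(Q)$ contains all $p$-elements of $N_G(Q)$, and it is normal in $N_G(Q)$ by the Frattini argument. Since $N_G(S)$ controls fusion in $S$, the definition extends by conjugation to all nontrivial $p$-subgroups. By the choice of $R$,
\[ \Theta(Q)\cap N_G(S)=R\cap N_G(Q). \]
In particular, $\Theta(S)=R$. If $Q,Q'\le S$ are nontrivial and $L=N_G(Q)\cap N_G(Q')$, then $L=O^{p'}(L)N_L(S)$, and hence
\[ \Theta(Q)\cap L=O^{p'}(L)(R\cap L)=\Theta(Q')\cap L. \]
So the family is balanced. The same equality shows that
\begin{equation}\label{e:test}
\parbox{0.8\textwidth}{if the inertia group $I\neq1$ of a tail normalizes a $p$-subgroup $P\ne1$, then the tail is bad if and only if $I\nleq\Theta(P)$.}
\end{equation}

\step{Step 2:} Suppose there are bad tails, and let $u>1$ be their smallest top break. Consider minimal bad tails together with $p$-subgroups $P$ such that the local monodromy $\rho$ takes values in $P\rtimes\gen c$, where $c=\rho(\gamma)$. Choose such a pair with $|P|$ as large as possible, and assume $P\le S$. By \eqref{e:test}, $c\notin\Theta(P)$.

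Set $L=O^{p'}(C_G(P))\le\Theta(P)$, $B=O^p(L)$, and $N=O_{p'}(B)$. By the focal subgroup theorem, $B\cap S=[S,N_L(S)]$. Since $P\le Z(L)$, coprime action gives $B\cap P=1$. If $[B,c]$ had order divisible by $p$, then Lemma \ref{l:enlarge} and \eqref{e:test} would give a bad tail with top break $u$ and with $P\times P'$ in place of $P$. So $[B,c]\le N$.

Thus $c$ centralizes the normal subgroup $B/N$ of $L/N$, and hence $[L/N,c]\le C_{L/N}(B/N)$. This centralizer is a normal $p$-subgroup, because $Z(B/N)$ and $L/B$ are $p$-groups. So it lies in $SN/N$, and $c$ normalizes $SN$. By Sylow's theorem, there is $c_0\in Nc\cap N_G(S)$. It is a $p'$-element that acts on $P$ as $c$ does. Also $c_0\notin\Theta(P)$, so $c_0\notin R$. In particular, $c_0$ is not of Singer type on $S$.

\step{Step 3:} Set $M=NS\gen c\le N_G(P)$, and let $m$ be the order of $c_0$. Let $\rho^0\colon\Gamma\to S\rtimes\gen{c_0}$ agree with $\rho$ on $\Gamma^+$ and send $\gamma$ to $c_0$. Regard $\KG(\rho^0)$ as a $c_0$-equivariant $S$-torsor over the affine line with coordinate $x$, where $x^m=t$. Let $(v_1,j_1)$ and $(v_2,j_2)$ be the parameters given by Lemma \ref{l:param}.

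Over a valued field, choose $a_1,a_2$ algebraically independent over $k$ with $|a_i|<1$. Let $X$ be the $S\rtimes\gen{c_0}$-cover defined by the sum of torsors
\[ \KG(\rho^0)+a_1v_1x^{j_1}+a_2v_2x^{j_2}. \]
Its residue cover at $\eta_{0,1}$ is $\KG(\rho^0)$. By Proposition \ref{p:graft}, there is a tail $Y$ with local monodromy in $M$ that agrees with that of $X$ modulo $N$. Its top break is $u$, since $j_i/m\le1<u$. It is bad by \eqref{e:test}, since $NS\le\Theta(P)$. So $Y$ is a minimal bad tail.

Revalue so that $\log|a_1|$ and $\log|a_2|$ are positive and linearly independent over $\mathbb{Q}$. Let $K$ be the new field. For large $r$, the functions $f$ and $\delta$ of $Y$ are those of $X$. In particular, $f=u\log r$ for large $r$.

By the integral formula in Lemma \ref{l:disc}, $\delta$ is the average of the functions $f_\psi$ of the cyclic torsors obtained by applying the characters $\psi$ of $S$. Each of these torsors is the sum of one defined over $k$ and at most two Artin--Schreier torsors $\alpha x^j$, with distinct $j$ and with $|\alpha|>1$. For large $r$, the first summand has $f$ equal to a multiple of $\log r$, and the others have $f=(j/m)\log r+\log|\alpha|$. These affine functions are distinct, so $f_\psi$ is eventually the largest of them. Hence for large $r$,
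\[ \delta=\mu\log r+\kappa\qquad\text{with }\kappa\ge0. \]

Let $\xi$ be as in Proposition \ref{p:minimal}. Since $f$ is affine above $\xi$, we have $\xi=\eta_{\beta,1}$ for some $\beta\in K$. The function $\delta-\mu\log r-\kappa$ is convex on the ray above $\xi$ and is eventually zero. So it is nonnegative and nonincreasing. Its value at $\xi$ is $-\kappa\le0$, so it vanishes identically. By Lemma \ref{l:integral}, the local monodromy of $Y$ is defined over $\OK((1/(t-\beta)))$.

\step{Step 4:} Let $z^m=t-\beta$, normalized so that $x=z(1+\beta z^{-m})^{1/m}$. The tame quotient of the integral torsor found in Step 3 is a Kummer extension. Dividing by $N$ and pulling back to $z$, we conclude that the class of $X$ in $H^1(K((1/z)),S)$ comes from $\OK((1/z))$. In other words, its coefficients in \eqref{e:ASW} lie in $S\otimes\W(\OK)$.

We compute these coefficients. Since $j_i\le m$, the difference $x^{j_i}-z^{j_i}$ lies in $K[[1/z]]$. So the two added terms contribute $a_iv_iz^{j_i}$. The expansion of $x$ in terms of $z$ has coefficients that are polynomials in $\beta$. By the naturality of \eqref{e:ASW}, the contribution of $\KG(\rho^0)$ is therefore $\sum_jw_jz^j$, where $w_j\in S\otimes\W(k[\beta^{1/p^\infty}])$.

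Fix a decomposition $S=\bigoplus_l\Z/p^{e_l}$. For a perfect ring $R_0$, each element of $\W(R_0)/p^e$ can be written uniquely as $\sum_{n<e}p^n[r_n]$. Taking the last coordinate $r_{e_l-1}$ in each summand defines a map of sets
\[ \pi\colon S\otimes\W(R_0)\longrightarrow\Omega_1(S)\otimes R_0. \]
It is natural in $R_0$, and satisfies $\pi(w+v)=\pi(w)+v$ for $v\in\Omega_1(S)\otimes R_0$. Apply $\pi$ to the coefficient of $z^{j_i}$. Then apply a $k$-linear form that sends $v_i$ to $1$ and $v_{3-i}$ to $0$. We obtain
\[ a_i+A_i\in\OK\qquad\text{for some }A_i\in k[\beta^{1/p^\infty}]\qquad(i=1,2). \]
Thus $|A_i|=|a_i|>1$. This forces $|\beta|>1$, and then each $|A_i|$ is a rational power of $|\beta|$. So $\log|a_1|$ and $\log|a_2|$ are linearly dependent over $\mathbb{Q}$, contrary to their choice. Hence there are no bad tails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CrD}]
\textbf{(a)} We use induction on $|G|$. Suppose some $1\ne Q\le S$ is central in $G$. By coprime action, $\Aut_G(S)\cong\Aut_{G/Q}(S/Q)$, and $[S,w]\cong[S/Q,w]$ for each $w\in\Aut_G(S)$. So the result follows from that for $G/Q$, or is trivial if $Q=S$. Otherwise, each $O^{p'}(C_G(Q))$ is a proper subgroup with Sylow subgroup $S$, and its automizer is generated by generalized reflections. A nonidentity automorphism of Singer type is itself a generalized reflection. So the result follows from Theorem \ref{ThC}.

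\step{(b)} Since $N_G(S)$ controls fusion, every $\Aut_G(S)$-invariant subgroup of $S$ is strongly closed. By Theorem \ref{ThA}, the $p'$-group $\Aut_G(S)$ acts indecomposably on $S$. So $S$ is homocyclic by \cite[Theorem 5.2.2]{Go}. An invariant decomposition of $S/\Phi(S)\cong\Omega_1(S)$ would lift to one of $S$. Hence $\Omega_1(S)$ is irreducible by Maschke's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CrE}]
Such a module $V$ has trivial source and vertex $S$. For each $1\ne Q\le S$, its Brauer quotient $V(Q)$ is a one-dimensional $kN_G(Q)$-module, so $O^{p'}(C_G(Q))$ acts trivially on it. Also, $V(Q)$ and $V(S)$ are isomorphic as modules over $N_G(Q)\cap N_G(S)$. By Theorem \ref{ThC}, $N_G(S)\cap O^{p'}(G)$ acts trivially on $V(S)$. Since $G=O^{p'}(G)N_G(S)$, the module $V(S)$ extends to a one-dimensional $kG$-module. This extension and $V$ both have Green correspondent $V(S)$, so they are isomorphic.
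\end{proof}

\end{document}
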